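\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{lemmaB}{Lemma B}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Lacunary maximal operators over convex curves]
{Lacunary Maximal Operators over Convex Curves at the Critical Flatness
via Shifted Maximal Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lacunary maximal operator, Convex curve, Shifted maximal function,
Restricted weak type, Incidence estimate}

\begin{abstract}
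Seeger and Wright characterized the convex planar curves whose lacunary maximal
operator is bounded on $L^2$, and asked what happens on $L^q$ for $q\neq2$.
Let $q_0=(\sqrt{13}-1)/2$. For $q_0<q<3$, $q\ne2$, we prove that the operator
is of restricted weak type $(q,q)$ if and only if all caps of height $\delta$
have length $O((\log\frac1\delta)^{-1/q})$. For every $1<q<\infty$ we find the
critical logarithmic decay of the caps that forces $L^q$ boundedness. It
matches the necessary condition of Seeger and Wright exactly when
$q_0\le q\le3$, and outside this interval their condition is not sufficient.
The proof combines the sharp logarithmic bound for shifted maximal functions
with a bilinear estimate of Szemer\'edi--Trotter type.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded open convex set containing the origin, and
let $\sigma$ be arclength measure on $\partial\Omega$. The associated lacunary
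maximal operator is
\[
\MM f(x):=\sup_{k\in\Z}\int_{\partial\Omega}|f(x-2^ky)|\,d\sigma(y).
\]
If $\Omega$ is a disc, then $\MM$ is bounded on $L^q(\R^2)$ for all $q>1$
\cite{Ca,CW}, and the same is true whenever $\wh\sigma$ has power decay
\cite{DR}. For estimates near $L^1$, see \cite{Ch,CK,STW} and the survey
\cite{RS}. If $\partial\Omega$ contains a line segment, then $\MM$ is unbounded
for every finite $q$. This article concerns the transition between the two
extremes, which takes place on a logarithmic scale. No smoothness of
$\partial\Omega$ is assumed.

For a unit vector $\theta$, let $\Lambda(\theta,\delta)$ be the length of the
cap formed by the points of $\partial\Omega$ within distance $\delta$ of the
supporting line with outer normal $\theta$. We fix a small $\delta_0>0$ and
recall the following result.

\begin{theoremA}[\cite{SW}]
Let $1<q<\infty$. If $\MM$ is bounded on $L^q(\R^2)$, then
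\begin{equation}\label{E:SW}
\sup_\theta\int_0^{\delta_0}\Lambda(\theta,\delta)^q\,\frac{d\delta}{\delta}
<\infty.
\end{equation}
For $q=2$, this condition is also sufficient.
\end{theoremA}

Directly after their Theorem 1.2, Seeger and Wright \cite{SW} pose the problem
of finding necessary and sufficient conditions on $\partial\Omega$ when
$q\neq2$. We will work with the condition
\begin{equation}\tag{$F_r$}
\sup_\theta\Lambda(\theta,\delta)\le C\Big(\log\frac1\delta\Big)^{-1/r},
\qquad 0<\delta<\delta_0.
\end{equation}
Since $\Lambda$ is monotone in $\delta$, \eqref{E:SW} implies $(F_q)$. In turn,
$(F_r)$ implies \eqref{E:SW} for every $q>r$. Standard interpolation of the
$L^2$ estimates behind Theorem A gives $L^q$ boundedness under $(F_r)$ when
$r<\min\{2,2(q-1)\}$. We know of no better earlier result for general convex
curves.

Our first theorem is a necessary and sufficient condition. Throughout,
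\[
q_0:=\frac{\sqrt{13}-1}{2}=1.302\ldots
\]

\begin{theorem}\label{T:char}
Let $q_0<q<3$ and $q\neq2$. Then $\MM$ is of restricted weak type $(q,q)$ if
and only if $\Omega$ satisfies $(F_q)$.
\end{theorem}

The numbers $q_0$ and $3$ cannot be improved. The next theorem gives the
critical flatness for every $q$. Let
\[
r_*(q):=\begin{cases}
\dfrac{3(q-1)}{2-q}&\text{if }1<q\le q_0,\\[2mm]
q&\text{if }q_0\le q\le3,\\
3&\text{if }3\le q<\infty.
\end{cases}
\]

\begin{theorem}\label{T:sharp}
Let $1<q<\infty$. If $\Omega$ satisfies $(F_r)$ with $0<r<r_*(q)$, then
\begin{equation}\label{E:bound}
\|\MM f\|_{L^q(\R^2)}\le C\|f\|_{L^q(\R^2)}.
\end{equation}

Conversely, for each $r>0$ there is a domain $\Omega$ satisfying $(F_r)$ such
that $\MM$ fails to be of restricted weak type $(q,q)$ whenever $r>r_*(q)$.
\end{theorem}

Let $r_\Omega$ be the infimum of the exponents for which \eqref{E:SW} holds.
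Theorems A and \ref{T:sharp} have the following immediate consequence.

\begin{corollary}\label{C:main}
If $q_0\le q\le3$, then $\MM$ is bounded on $L^q(\R^2)$ when $r_\Omega<q$ and
unbounded when $r_\Omega>q$. If $1<q<q_0$ or $3<q<\infty$, then there is a
domain satisfying \eqref{E:SW} for which $\MM$ is unbounded on $L^q(\R^2)$.
\end{corollary}

The starting point of the proofs is the method of Dosidis, Park and
Slav\'ikov\'a \cite{DPS}. They split a rough kernel into frequency pieces as in
\cite{DR}, write each piece as an average of shifted operators, and pay for the
shift with the optimal power of its logarithm. In our setting, an arc of length
$\ell$ that is flat to within $2^{-N}$ acts like $\ell$ times a maximal
operator with a shift of size $2^N$. The norm of that operator on $L^q$ is about
$N^{1/q}$, and this explains $(F_q)$.

A general convex curve can have $1/\ell$ such arcs, and adding their norms
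loses too much. We therefore apply the sharp shifted estimate only at the coarse
resolution at which a cluster of arcs begins to separate. At finer resolutions
we count the points where many arcs contribute at once, using a bilinear
analogue of the Szemer\'edi--Trotter theorem \cite{ST}. The number $3$ comes
from the exponent in that theorem.

Several other ingredients are borrowed. The passage to bilinear expressions is
the broad--narrow argument of Bourgain and Guth \cite{BG}. Counting incidences
by separating high and low frequencies is an idea we take from Guth, Solomon and
Wang \cite{GSW}. The endpoint summations follow Bourgain \cite{Bo}. The
counterexamples are built on the grid configuration of Elekes \cite{El}. For
rough singular integrals, an analogous dependence of boundedness on $q$ under
logarithmic hypotheses was found in \cite{GHR}.

Two parts of the problem remain open. At the critical exponent,
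Theorem \ref{T:char} characterizes restricted weak type, and we do not decide
whether \eqref{E:SW} itself gives strong type for $q\in[q_0,3]\setminus\{2\}$.
Outside $[q_0,3]$, Theorem \ref{T:sharp} gives a sufficient condition with the
optimal exponent, but not a characterization.

\medskip
{\bf Organization of the paper.}
Section \ref{S:prelim} records the shifted maximal inequality and decomposes
the operator. Section \ref{S:inc} contains the incidence estimate.
Theorems \ref{T:char} and \ref{T:sharp} are proved in Sections \ref{S:char} and
\ref{S:sharp}.

\medskip
{\bf Notation.}
Constants implicit in $\lesssim$ and $\sim$ may depend on $\Omega$ and on the
exponents. The letters $\ell$, $\eta$, $L$ denote powers of $2$ in $(0,1]$, and
$\DD(\eta)$ is the set of dyadic subintervals of $[0,1)$ of length $\eta$. For a
measure $\nu$, its image under $y\mapsto2^ky$ is $(\nu)_k$. We write
$\|\cdot\|_p$ for the $L^p(\R^2)$ norm and use Borel representatives of all
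functions.

\section{Preliminaries}\label{S:prelim}

We fix a radial Schwartz function $\Theta$ with $\wh\Theta=1$ for $|\xi|\le1$
and $\wh\Theta=0$ for $|\xi|\ge2$, and put $\Theta_R=R^{-2}\Theta(\cdot/R)$.

\subsection{The shifted maximal inequality}
Let $\Phi_Rg(x)$ be the average of $|g|$ over the disc of radius $R$ centered
at $x$. Let $M_Rg=\sup_{R'\ge R}\Phi_{R'}g$, and let $M$ be the
Hardy--Littlewood maximal operator. Then
\begin{equation}\label{E:MR}
M_Rg(x)\lesssim Mg(x')\ \text{ if }|x-x'|\le2R,
\qquad\text{and so}\qquad M_Rg\lesssim\Phi_R(Mg).
\end{equation}
The next inequality is the maximal counterpart of the shifted square function
estimates in \cite{DPS}; see \cite[Chapter II, 5.10]{St} and \cite{Mu}.

\begin{lemmaB}
For $y\in\R^2$ and $W>0$,
\[
\Big\|\sup_{k\in\Z}\Phi_{2^kW}g(\cdot-2^ky)\Big\|_2
\lesssim\big(\log(e+|y|/W)\big)^{1/2}\|g\|_2.
\]
\end{lemmaB}

\begin{proof}
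We may take $W=1$ and $g\ge0$, and majorize $\Phi_1$ by convolution with a
Schwartz function $\varphi\ge0$. The unshifted convolutions are bounded by
$CMg$. The difference between the shifted and unshifted convolution at scale
$2^k$ has multiplier
$\wh\varphi(2^k\xi)(e^{-2\pi i2^k\langle y,\xi\rangle}-1)$. The squared moduli
of these multipliers sum to $O(\log(e+|y|))$, and Plancherel's theorem applies.
\end{proof}

\subsection{Reduction to a graph}
Until the end of Subsection \ref{SS:below}, we assume $(F_r)$ for some
$0<r<3$. After a dilation, $\partial\Omega$ is covered by finitely many arcs
which, in rotated coordinates, have the form $\Gamma([0,1))$ with
$\Gamma(t)=(t,\gamma(t))$. Here $\gamma$ is convex and Lipschitz on $\R$, and
$\Gamma([-1,2])\subset\partial\Omega$. For $J\subset[0,1)$, let $\mu_J$ be the
image under $\Gamma$ of Lebesgue measure on $J$, and let $\mu=\mu_{[0,1)}$. It
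suffices to bound $\sup_k|(\mu)_k*f|$.

Let $a$ be the right derivative of $\gamma$. If $-1\le t<t'\le2$, then
$\Gamma([t,t'])$ lies within distance $3(a(t')-a(t))$ of a supporting line.
Hence $(F_r)$ gives
\begin{equation}\label{E:slope}
a(t')-a(t)\ge2^{-C(t'-t)^{-r}}.
\end{equation}
We set
\[
N(\eta):=C_0\eta^{-r},\qquad\Delta(\eta):=2^{-N(\eta)/4},
\]
with $C_0$ so large that, for $t,t'\in[-1,2]$,
\begin{equation}\label{E:gap}
a(t')-a(t)\ge\Delta(\eta)\ \text{ if }t'-t\ge\eta/4,
\qquad\Delta(\eta)\le\eta^{10}/8.
\end{equation}

\begin{lemma}\label{L:fourier}
Let $|\xi|\ge2$ and $s=(\log|\xi|)^{-1/r}$. Then
\begin{equation}\label{E:fourier}
\sum_{I\in\DD(\eta)}|\wh{\mu_I}(\xi)|^2\lesssim s\min\{\eta,s\}+(\eta|\xi|)^{-1}.
\end{equation}
In particular,
\begin{equation}\label{E:fourier2}
\sum_{I\in\DD(L)}|\wh{\mu_I}(\xi)|^2\lesssim\eta^2
\quad\text{if }L\ge\eta\text{ and }|\xi|\ge\Delta(\eta)^{-2}.
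\end{equation}
\end{lemma}

\begin{proof}
The set $J=\{t\in[0,1):|\xi_1+a(t)\xi_2|\le|\xi|^{1/2}\}$ is an interval. If it
is nonempty and $|\xi|$ is large, then $|\xi_2|\sim|\xi|$, so $a$ varies by
$O(|\xi|^{-1/2})$ on $J$. Thus $|J|\lesssim s$ by \eqref{E:slope}. Since $a$ is
monotone, van der Corput's lemma gives
$|\wh{\mu_I}(\xi)|\le|I\cap J|+C|\xi|^{-1/2}$. Now square and sum.
\end{proof}

\subsection{Decomposition of the operator}
For $\ell\le1/4$ we write $N=N(\ell)$ and
\[
\Psi:=\Theta_{2^{-N(\ell/2)}}-\Theta_{2^{-N}},\qquad
T_{J,k}f:=(\mu_J*\Psi)_k*f.
\]
We abbreviate $T_k=T_{[0,1),k}$ and put $\mathcal T_\ell f=\sup_k|T_kf|$. Note
that $\|\Psi\|_1\lesssim1$ and that $\wh\Psi$ is supported where
$2^N\le|\xi|\le2^{8N+1}$. By telescoping, and by \eqref{E:fourier2} and
Plancherel's theorem,
\begin{equation}\label{E:decomp}
\sup_k|(\mu)_k*f|\lesssim Mf+\sum_{\ell\le1/4}\mathcal T_\ell f,
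\qquad\|\mathcal T_\ell f\|_2^2\lesssim N\ell^2\|f\|_2^2.
\end{equation}
A \emph{block} is one of the sets $\KK=\Z\cap[lN,(l+1)N)$, $l\in\Z$.

An \emph{$L$-pair} is a pair $A,A'\in\DD(L)$ whose distance is between $L$ and
$4L$. We define
\[
\BB_{\ell,k}f:=\max_{I\in\DD(\ell)}|T_{I,k}f|,\qquad
\BB_{L,k}f:=\max_{(A,A')}\min\{|T_{A,k}f|,|T_{A',k}f|\}\quad(L>\ell),
\]
where the second maximum runs over the $L$-pairs. We claim that
\begin{equation}\label{E:broad}
|T_kf|\le7\sum_{\ell\le L\le1/2}\BB_{L,k}f.
\end{equation}
Fix $x$. Let $m_L$ be the maximum of $|T_{J,k}f(x)|$ over all unions $J$ of at
most three consecutive members of $\DD(L)$. An interval $J$ competing for
$m_{2L}$ consists of at most six members of $\DD(L)$. Select the member with the
largest contribution. Together with its neighbors in $J$, it contributes at
most $m_L$. Each of the at most four remaining members forms an $L$-pair with
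it. Hence $m_{2L}\le m_L+4\BB_{L,k}f(x)$. As $m_\ell\le3\BB_{\ell,k}f(x)$, the
claim follows. We also note that, by \eqref{E:fourier2} for the second bound,
\begin{equation}\label{E:trivial}
\|\BB_{L,k}f\|_\infty\lesssim L\|f\|_\infty,\qquad
\|\BB_{L,k}f\|_2\lesssim\ell\|f\|_2.
\end{equation}

\section{A bilinear incidence estimate}\label{S:inc}

In this section we fix $\eta\le1/4$ and $0<\rho\le\eta^{10}$. The members of
$\DD(\eta)$ are called \emph{leaves}, and $I(t)$ is the leaf containing $t$. A
point $t\in[0,1)$ is \emph{regular} if it is at distance greater than $\rho$
from the endpoints of $I(t)$ and
\[
a(t+\rho)-a(t-\rho)\le\tfrac14\min\{a(t+\eta)-a(t),\,a(t)-a(t-\eta)\}.
\]
Let $\mathcal R$ be the set of regular points. If $t,t'\in\mathcal R$ and
$|t-t'|\ge\eta$, then
\begin{equation}\label{E:stable}
\tfrac12|a(t)-a(t')|\le|a(t+\tau)-a(t'+\tau)|\le\tfrac32|a(t)-a(t')|,
\qquad|\tau|\le\rho.
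\end{equation}

We next thicken a function $0\le g\in L^2(\R^2)$ in the vertical direction. Let
$0<\beta<1$. For $i\in\Z$ and $y_1\in\R$, let
\[
E_i(y_1):=\{y_2:2^i\le g(y_1,y_2)<2^{i+1}\},
\]
and let $\mathcal J_i(y_1)$ be the family of maximal dyadic intervals $J$ with
$|E_i(y_1)\cap J|>\beta|J|$. For almost every $y_1$, these intervals are
disjoint, cover almost all of $E_i(y_1)$, and satisfy
\begin{equation}\label{E:stop}
|E_i(y_1)\cap J|\le2\beta|J|.
\end{equation}
We define
\[
g^\beta(y):=\sup\{2^i:y_2\in15J\text{ for some }J\in\mathcal J_i(y_1)\},
\]
with $\sup\emptyset=0$. Then
\begin{equation}\label{E:thick}
\|g^\beta\|_2^2\le15\beta^{-1}\|g\|_2^2.
\end{equation}

Suppose that a function $0\le g_I\in L^2$ is given for each leaf $I$. For an
$L$-pair $(A,A')$ with $L\ge\eta$, we put
\[
u_{A,k}(x):=\int_{A\cap\mathcal R}g_{I(t)}(x-2^k\Gamma(t))\,dt,\qquad
U_k:=\sum_{I\subset A\cup A'}(\mu_I)_k*g_I^\beta,
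\]
and $W:=\rho\Delta(L)/8$. The following lemma is the main result of this
section. Its point is the factor $\beta^2$, which outweighs the loss
$\beta^{-1}$ in \eqref{E:thick}.

\begin{lemma}\label{L:inc}
There is $c_0>0$, depending only on $\Omega$, such that for all $\lambda>0$ and
$k\in\Z$,
\[
\lambda^2\big|\{\min(u_{A,k},u_{A',k})>\lambda,\ M_{2^kW}U_k\le c_0\lambda\}\big|
\lesssim\beta^2\|U_k-\Theta_{2^k\rho}*U_k\|_2^2.
\]
\end{lemma}

We first show how the functions $u_{A,k}$ control the operator.

\begin{lemma}\label{L:dom}
Let $\ell\le\eta\le L$, $L>\ell$ and $f\in L^2$. There are functions $g_I\ge0$,
independent of $k$, and functions $\mathcal E_k$ such that
\[
\BB_{L,k}f\le\max_{(A,A')}\min\{u_{A,k},u_{A',k}\}+\mathcal E_k,\qquad
\sum_I\|g_I\|_2^2\lesssim\|f\|_2^2,\qquad
\|\mathcal E_k\|_2\lesssim\eta^6\|f\|_2.
\]
\end{lemma}

\begin{proof}
We begin by showing that
\begin{equation}\label{E:irregular}
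|[0,1)\setminus\mathcal R|\lesssim\rho\eta^{-1}N(\eta)\lesssim\eta^6.
\end{equation}
The points near endpoints of leaves have measure $O(\rho/\eta)$. Consider
$J=[b,b+\eta/2)\in\DD(\eta/2)$ and $\psi(t)=a(b+\eta)-a(t)$. On the
$\rho$-neighborhood of $J$, the function $\psi$ is nonincreasing and
$\Delta(\eta)\le\psi\lesssim1$. If $t\in J$ and
$a(t+\rho)-a(t-\rho)>\frac14(a(t+\eta)-a(t))$, then
\[
\log\psi(t-\rho)-\log\psi(t+\rho)\ge\log\tfrac54.
\]
The left side is nonnegative, and its integral over $J$ is $O(\rho N(\eta))$.
The condition involving $a(t)-a(t-\eta)$ is symmetric. Summing over $J$ gives
\eqref{E:irregular}.

Let $S_I$ be the Fourier projection onto the set of those $\xi$ for which
$-\xi_1/\xi_2$ is within distance $\Delta(\eta)/3$ of $[\inf_Ia,\sup_Ia]$. By
\eqref{E:gap}, each $\xi$ lies in at most two of these sets. If $\xi$ is outside
the set for $I$, then $|\xi_1+a(t)\xi_2|\gtrsim\Delta(\eta)|\xi|$ on $I$. On the
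support of $\wh\Psi$ we have $|\xi|\ge\Delta(\eta)^{-4}$. Van der Corput's lemma
therefore gives
\[
\|T_{I,k}(f-S_If)\|_2\lesssim\Delta(\eta)^3\|f\|_2.
\]
With $g_I:=CM(S_If)$ we have $|T_{I,k}S_If|\le(\mu_I)_k*g_I$. Hence
$|T_{A,k}f|\le u_{A,k}+\mathcal E_k$ for all $A\in\DD(L)$, where
\[
\mathcal E_k:=\sum_I|T_{I,k}(f-S_If)|+\sum_I(\mu_{I\setminus\mathcal R})_k*g_I.
\]
The bound for $\|\mathcal E_k\|_2$ follows from \eqref{E:gap} and
\eqref{E:irregular}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:inc}]
The map $g\mapsto g^\beta$ commutes with dyadic dilations, so we take $k=0$ and
omit this index. Let $\mathcal S$ be the set to be estimated, and write
$w_I=g_I^\beta$. We may discard a null set of points $x\in\mathcal S$ and, for
each $x$, a null set of parameters $t$.

\emph{Step 1. Thin parameters.}
Fix $x\in\mathcal S$. Let $t\in(A\cup A')\cap\mathcal R$ be such that
$g_{I(t)}$ is positive at $y=x-\Gamma(t)$. In the construction of $w_{I(t)}$,
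the coordinate $y_2$ belongs to a unique set $E_{i(t)}(y_1)$ and to a unique
interval $J(t)\in\mathcal J_{i(t)}(y_1)$. Put $\omega(t)=|J(t)|$, and call $t$
\emph{thin} if $\omega(t)\le W$.

If $t$ is not thin, then $w_{I(t)}(y+ze_2)\ge g_{I(t)}(y)/2$ for $|z|\le W$.
These parameters thus contribute to $u_A(x)+u_{A'}(x)$ at most
\[
\frac1W\int_{A\cup A'}\int_{-W}^Ww_{I(t)}(x-\Gamma(t)+ze_2)\,dz\,dt
\lesssim\Phi_{CW}U(x)\le c_0\lambda.
\]
The first inequality holds because the map $(t,z)\mapsto x-\Gamma(t)+ze_2$
preserves measure, and because each point $y'=x-\Gamma(t)+ze_2$ satisfies
$|y'+\Gamma(t')-x|\le CW$ for a set of $t'\in I(t)$ of measure at least $W$.

Let $\nu_x$ be the measure $2^{i(t)}dt$ on the thin parameters. If $c_0$ is
small, we conclude that $\nu_x(A)\ge\lambda/4$ and $\nu_x(A')\ge\lambda/4$.

\emph{Step 2. Good pairs.}
For thin $t_0$ and $t$, one in $A$ and one in $A'$, let
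\[
d(t_0,t):=\frac{\omega(t)}{|a(t)-a(t_0)|}\le\frac W{\Delta(L)}=\frac\rho8.
\]
Call such a pair $(t_0,t_1)$ \emph{good} for $x$ if
$\omega(t_0)\le\omega(t_1)$ and the following set $G$ has
$\nu_x(G)\ge\lambda/16$. The set $G$ consists of the thin $t$ which lie in the
same interval, $A$ or $A'$, as $t_1$ and satisfy
\[
\omega(t)\ge\omega(t_0),\qquad d(t_0,t)\ge d(t_0,t_1).
\]

The good pairs have $\nu_x\otimes\nu_x$-measure at least $\lambda^2/128$.
Indeed, by symmetry we may assume that a $\nu_x$-median of $\omega$ on $A$ is at
most a median on $A'$. Then there are sets $A_0\subset A$ and $A_1\subset A'$,
each of measure at least $\lambda/8$, with $\sup_{A_0}\omega\le\inf_{A_1}\omega$.
For $t_0\in A_0$, every $t_1\in A_1$ at which $d(t_0,\cdot)$ is at most its
median on $A_1$ gives a good pair.

\emph{Step 3. The region of a good pair.}
Let $(t_0,t_1)$ be good for $x$, and put $s_j=x_1-t_j$. For $s\in\R$, define
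$z_s(x')=x_2'-\gamma(x_1'-s)$, so that
$x'-\Gamma(x_1'-s)=(s,z_s(x'))$. Consider
\[
R:=\{x'\in\R^2:z_{s_0}(x')\in J(t_0),\ z_{s_1}(x')\in J(t_1)\}.
\]
This set contains $x$. The difference $z_{s_0}-z_{s_1}$ is a monotone function
of $\tau=x_1'-x_1$ alone. By \eqref{E:stable}, for $|\tau|\le\rho$ its
derivative has modulus between $D/2$ and $3D/2$, where $D=|a(t_1)-a(t_0)|$. On
$R$ it deviates from its value at $x$ by at most $2\omega(t_1)$. Consequently,
\begin{equation}\label{E:tau}
|\tau|\le4d(t_0,t_1)\le\rho/2\quad\text{on }R,
\end{equation}
and $(z_{s_0},z_{s_1})$ maps $R$ bijectively onto $J(t_0)\times J(t_1)$, with
Jacobian between $D/2$ and $3D/2$ in modulus. Let $E^j$ be the set
$E_{i(t_j)}(s_j)$ associated with $g_{I(t_j)}$. Then \eqref{E:stop} gives
\begin{equation}\label{E:LW}
|\{x'\in R:z_{s_0}(x')\in E^0,\ z_{s_1}(x')\in E^1\}|\le12\beta^2|R|.
\end{equation}

Now let $x'\in R$, $t\in G$ and $s=x_1-t$. We have
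\[
z_s(x')-z_s(x)=z_{s_0}(x')-z_{s_0}(x)+\int_0^\tau\big(a(t_0+v)-a(t+v)\big)\,dv.
\]
By \eqref{E:stable}, \eqref{E:tau} and the definition of $G$, the modulus of
this expression is at most
\[
\omega(t_0)+6|a(t)-a(t_0)|\,d(t_0,t_1)\le7\omega(t).
\]
Thus $z_s(x')\in15J(t)$, which means that
$w_{I(t)}(x'-\Gamma(t+\tau))\ge2^{i(t)}$. Since $t$ is regular,
$t+\tau\in I(t)$. Integration over $G$ gives $U(x')\ge\lambda/16$.

Moreover, $|x'-x|\lesssim\rho$ and $\rho\ge W$, so
$|\Theta_\rho*U(x')|\lesssim M_WU(x)\le c_0\lambda$. For small $c_0$ it follows
that
\begin{equation}\label{E:RinN}
R\subset\mathcal N:=\{U\le2|U-\Theta_\rho*U|\}.
\end{equation}

\emph{Step 4. Counting.}
By Step 2,
\[
\frac{\lambda^2}{128}|\mathcal S|\le
\int_{\mathcal S}\iint_{\text{good pairs}}2^{i(t_0)+i(t_1)}\,dt_0\,dt_1\,dx.
\]
We change variables from $(t_0,t_1)$ to $(s_0,s_1)$ and split the integral
according to the labels $I_j=I(t_j)$ and $i_j=i(t_j)$.

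Fix $s_0$, $s_1$ and the labels, and consider all $x$ that contribute. Each lies
in its own region $R$, and in the subset of $R$ described in \eqref{E:LW}. Any
two of these regions coincide or are disjoint. So the contributing points have
measure at most $12\beta^2$ times that of the union of the regions. By
\eqref{E:tau} and \eqref{E:RinN}, every point $x'$ of this union satisfies
\[
x'\in\mathcal N,\qquad x_1'-s_j\in I_j,\qquad
2^{i_j}\le w_{I_j}(x'-\Gamma(x_1'-s_j)),\qquad j=0,1.
\]
We sum the geometric series in $i_0$ and $i_1$, sum over the leaves, and
integrate in $s_0$ and $s_1$. The result is
\[
\frac{\lambda^2}{128}|\mathcal S|\le48\beta^2\int_{\mathcal N}U^2
\le192\beta^2\|U-\Theta_\rho*U\|_2^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T:char}}\label{S:char}

Throughout this section $H:=L/\ell$. For a given pair $(A,A')$ we write
\[
\mathfrak e:=\sum_{I\subset A\cup A'}\|g_I^\beta\|_2^2
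\lesssim\beta^{-1}\sum_{I\subset A\cup A'}\|g_I\|_2^2.
\]
Each leaf is involved in boundedly many $L$-pairs. By Plancherel's theorem and
the Cauchy--Schwarz inequality, every set $\KK\subset\Z$ satisfies
\begin{equation}\label{E:high}
\sum_{k\in\KK}\|U_k-\Theta_{2^k\rho}*U_k\|_2^2\lesssim\mathfrak e\,
\sup_\xi\sum_{\substack{k\in\KK\\2^k\rho|\xi|\ge1}}\ \sum_{I\in\DD(\eta)}
|\wh{\mu_I}(2^k\xi)|^2.
\end{equation}

\subsection{Sufficiency above $L^2$}\label{SS:above}
Assume $(F_r)$ with $2<r<3$. We prove restricted weak type $(r,r)$. The main
step is the estimate
\begin{equation}\label{E:weak2}
\lambda^2\Big|\Big\{\sup_k\BB_{L,k}f>2\lambda\Big\}\Big|
\lesssim L^{2-r}H^{-c}\|f\|_2^2,\qquad c=\frac{3-r}4.
\end{equation}
When $k$ ranges over a block, $\BB_{L,k}f$ depends only on the restriction of
$\wh f$ to an annulus, and these annuli have bounded overlap. We may thus
restrict the supremum to one block $\KK$. For $L=\ell$, \eqref{E:weak2} then
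follows from \eqref{E:trivial}, since $N\ell^2\sim\ell^{2-r}$.

For $L>\ell$, we use Lemmas \ref{L:inc} and \ref{L:dom} with
\[
\eta=\ell,\qquad\rho=\ell^{10},\qquad\beta=H^{(1-r)/2}.
\]
The errors are acceptable, because
$\sum_{k\in\KK}\|\mathcal E_k\|_2^2\lesssim\ell^9\|f\|_2^2$. Fix an $L$-pair and
let
\[
Y:=\Big\{\sup_kM_{2^kW}U_k>c_0\lambda\Big\}.
\]
By \eqref{E:MR},
\[
M_{2^kW}U_k(x)\lesssim\sum_{I\subset A\cup A'}\int_I
\Phi_{2^kW}(Mg_I^\beta)(x-2^k\Gamma(t))\,dt.
\]
This is a superposition of shifted averages. There are $2H$ leaves in the sum,
and $\log(1/W)\lesssim L^{-r}\log H$. Lemma B and the inequalities of Minkowski
and Cauchy--Schwarz give
\begin{equation}\label{E:Y}
\lambda^2|Y|\lesssim\ell^2H\log(1/W)\,\mathfrak e
\lesssim L^{2-r}H^{-1}(\log H)\,\mathfrak e.
\end{equation}
The exact exponent $1/2$ in Lemma B is needed here.

By \eqref{E:fourier}, the supremum in \eqref{E:high} is at most a constant times
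\[
\ell\sum_{1\le j\le N+1}j^{-1/r}+\ell^9\lesssim\ell^{2-r}=L^{2-r}H^{r-2}.
\]
Hence Lemma \ref{L:inc} yields
\[
\lambda^2\sum_{k\in\KK}|\{\min(u_{A,k},u_{A',k})>\lambda\}\setminus Y|
\lesssim\beta^2L^{2-r}H^{r-2}\mathfrak e=L^{2-r}H^{-1}\mathfrak e.
\]
We add this to \eqref{E:Y} and sum over the pairs. The total is
$O(L^{2-r}H^{(r-3)/2}(\log H)\|f\|_2^2)$, which proves \eqref{E:weak2}.

Now let $f=\chi_E$. For a fixed $H$, let $Z_H$ be the sum of the functions
$\sup_k\BB_{L,k}f$ over all $(\ell,L)$ with $L/\ell=H$. By \eqref{E:trivial},
the terms with $L\le c'\lambda$ add up to at most $\lambda/2$ if $c'$ is small.
By \eqref{E:weak2} and $r>2$, the sum of the other terms has norm
$O(\lambda^{1-r/2}H^{-c/2}|E|^{1/2})$ in the normable space $L^{2,\infty}$.
Therefore
\[
|\{Z_H>\lambda\}|\lesssim H^{-c}\lambda^{-r}|E|.
\]
Summing over $H$ in $L^{r,\infty}$ and using \eqref{E:decomp} and
\eqref{E:broad}, we obtain restricted weak type $(r,r)$.

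\subsection{Sufficiency below $L^2$}\label{SS:below}
This case rests on the following bound, which is also used for
Theorem \ref{T:sharp}.

\begin{proposition}\label{P:below}
Let $1<q<2$ and $p=q/(q-1)$. Assume $(F_r)$ with
\begin{equation}\label{E:cond}
r<\min\Big\{1+\frac2p,\ \frac3{p-2}\Big\}.
\end{equation}
Then there is $c>0$ such that
$\|\mathcal T_\ell\|_{L^q\to L^{q,\infty}}\lesssim\ell^{\min\{1-r/q,\,c\}}$.
\end{proposition}

We first record a consequence of Section \ref{S:inc} at a single scale.

\begin{lemma}\label{L:single}
Let $\ell\le\eta\le L/2\le1/4$, $\beta\ge\eta^{10}$, $\lambda>0$ and
$f\in L^2$. Put $N_\eta=\lceil N(\eta)\rceil$. Then
$\{\BB_{L,k}f>\lambda\}\subset X\cup Y$, where $Y$ is a union of dyadic squares
of side $2^{k-N_\eta}$, and
\[
\lambda^2|X|\lesssim\min\{1,\beta\}\eta^2\|f\|_2^2,\qquad
\lambda^2|Y|\lesssim\beta^{-1}\eta L\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
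We may take $k=0$. If $\beta\ge1$, use \eqref{E:trivial} and $Y=\emptyset$.
Otherwise apply Lemmas \ref{L:inc} and \ref{L:dom} with $\rho=\Delta(\eta)^2$,
so that $W\ge2^{-N_\eta}$. The set $\{\mathcal E_0>\lambda/2\}$ goes into $X$.

For each $L$-pair, put into $Y$ all dyadic squares of side $2^{-N_\eta}$ that
meet $\{M_WU_0>c_0\lambda/2\}$. By \eqref{E:MR}, $MU_0\gtrsim\lambda$ on these
squares. Their union thus has measure
$\lesssim\lambda^{-2}\|U_0\|_2^2\lesssim\lambda^{-2}\eta L\mathfrak e$. The rest
of $\{\min(u_{A,0},u_{A',0})>\lambda/2\}$ goes into $X$. By Lemma \ref{L:inc},
\eqref{E:high} and \eqref{E:fourier2}, it has measure
$\lesssim\lambda^{-2}\beta^2\eta^2\mathfrak e$. Now sum over the pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:below}]
Let $\kappa=p-r(p-1)=p(1-r/q)$, and note that $r<2$.

\emph{Step 1. A dual estimate for one block.}
Let $\KK$ be a block, let $F$ be the disjoint union of sets $F_k$, $k\in\KK$,
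with $0<|F|<\infty$, and let $|f_k|\le\chi_{F_k}$. We claim that for some $c>0$,
\begin{equation}\label{E:dual}
\Big\|\sum_{k\in\KK}\BB_{L,k}f_k\Big\|_p^p\lesssim L^\kappa H^{-c}|F|.
\end{equation}
Let $n_\lambda(x)$ be the number of $k\in\KK$ with $\BB_{L,k}f_k(x)>\lambda$,
and put
\[
Q(\lambda,n):=(\lambda n)^p|\{n_\lambda\ge n\}|/|F|.
\]
The norm in \eqref{E:dual} is at most $C|F|^{1/p}\sum Q(\lambda,n)^{1/p}$. The
sum runs over powers of two with $\lambda\lesssim L$ and
$1\le n\lesssim L^{-r}H^r$. By \eqref{E:trivial} and Chebyshev's inequality,
\[
Q(\lambda,n)\lesssim n^{p-1}\lambda^{p-2}\ell^2
=L^\kappa(nL^r)^{p-1}(\lambda/L)^{p-2}H^{-2}.
\]
Summing geometric series, we see that this proves \eqref{E:dual} when $H$ is
bounded. It also disposes of the terms with $nL^r\le H^{1/(p-1)}$ and of those
with $\lambda\le LH^{-r(p-1)/(p-2)}$. So let $H$ be large. There remain
$O(\log^2H)$ terms, and it suffices to show that each satisfies
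$Q(\lambda,n)\lesssim L^\kappa H^{-c}$.

Let $\varepsilon>0$ be small, and choose a power of two $V$ with
$V^r\sim nL^rH^{-\varepsilon}$. Then
\begin{equation}\label{E:V}
H^{1/(2r(p-1))}\le V\le H.
\end{equation}
We set
\[
\eta=L/V,\qquad\beta=\eta L\lambda^{-2}V^{-r}.
\]
Then $N_\eta\sim nH^{-\varepsilon}$. Also $\beta\gtrsim V^{-3}\ge\eta^3$, so
$\beta\ge\eta^{10}$ for large $H$.

Let $P$ be a dyadic square of side $2^k$, and let $P^*$ be a large fixed dilate
of $P$. Replacing $f_k$ by $f_k\chi_{P^*}$ changes $\BB_{L,k}f_k$ on $P$ by
$O(2^{-N}L)$, which is less than $\lambda/2$. Apply Lemma \ref{L:single} to
$f_k\chi_{P^*}$ at level $\lambda/2$, intersect the resulting sets with $P$, and
take the union over $P$. This gives
$\{\BB_{L,k}f_k>\lambda\}\subset X_k\cup Y_k$, where $Y_k$ is a union of dyadic
squares of side $2^{k-N_\eta}$, and
\[
|X_k|\lesssim\lambda^{-2}\beta^\vartheta\eta^2|F_k|,\qquad
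|Y_k\cap P|\lesssim V^r|F_k\cap P^*|,\qquad
\vartheta:=\min\Big\{1,\frac{p-2}2\Big\}.
\]
If $n_\lambda(x)\ge n$, then $x$ lies in at least $n/2$ of the sets $X_k$ or in
at least $n/2$ of the sets $Y_k$.

Since $\lambda\lesssim L$ and $2\vartheta\le p-2$, the first alternative
contributes to $Q(\lambda,n)$ at most a constant times
\[
n^{p-1}\lambda^{p-2}\beta^\vartheta\eta^2\lesssim
L^\kappa H^{\varepsilon(p-1)}V^{r(p-1)-2-(1+r)\vartheta}.
\]
The exponent of $V$ is $r(p-2)-3$ if $p\ge4$, and $(rp-p-2)/2$ if $p\le4$. It is
negative by \eqref{E:cond}. By \eqref{E:V}, this contribution is
$O(L^\kappa H^{-c})$ when $\varepsilon$ is small enough.

For the second alternative, let $\mathcal Y$ be the family of the squares of
side $2^{k-N_\eta}$ forming $Y_k$, $k\in\KK$, and let
$\Sigma=\sum_k\chi_{Y_k}$. Let $R$ be a dyadic square. The members of
$\mathcal Y$ inside $R$ for which $2^k$ exceeds the side of $R$ come from at
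most $N_\eta$ values of $k$. The other members inside $R$ have total area
$O(V^r|R|)$, because the sets $F_k$ are disjoint. Thus the members of
$\mathcal Y$ inside $R$ have total area at most $K|R|$, for an integer
$K\sim nH^{-\varepsilon}$.

For $j\ge1$, the set $\{\Sigma\ge2Kj\}$ is a disjoint union of members of
$\mathcal Y$. Chebyshev's inequality on each of them gives
$|\{\Sigma\ge2K(j+1)\}|\le\frac12|\{\Sigma\ge2Kj\}|$. Since
$|\{\Sigma\ge2K\}|\le\|\Sigma\|_1/K\lesssim V^r|F|/K$, we obtain
\[
|\{\Sigma\ge n/2\}|\lesssim e^{-cH^\varepsilon}n^{-1}H^{r+\varepsilon}|F|.
\]
As $\lambda^pn^{p-1}\lesssim L^\kappa H^{r(p-1)}$, the second alternative
contributes $O(L^\kappa H^{-1})$. This proves \eqref{E:dual}.

\emph{Step 2. Weak type for one block.}
By \eqref{E:broad} and \eqref{E:dual}, with a new $c>0$,
\[
\Big\|\sum_{k\in\KK}|T_kf_k|\Big\|_p\lesssim B|F|^{1/p},\qquad
B:=\ell^{\min\{1-r/q,\,c\}}.
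\]
The transposes of the $T_k$ are obtained by conjugating with $x\mapsto-x$, so
they satisfy the same bound. Let $F$ be a subset of finite measure of
$\{\max_{k\in\KK}|T_kf|>\lambda\}$. Split it into sets $F_k$ on which
$|T_kf|>\lambda$, and choose $f_k$ with $f_kT_kf=|T_kf|\chi_{F_k}$. Then
H\"older's inequality gives $\lambda|F|\lesssim B|F|^{1/p}\|f\|_q$. Hence
\begin{equation}\label{E:block}
\Big|\Big\{\max_{k\in\KK}|T_kf|>\lambda\Big\}\Big|
\lesssim B^q\lambda^{-q}\|f\|_q^q.
\end{equation}

\emph{Step 3. All scales.}
Take the Calder\'on--Zygmund decomposition $f=g+\sum_Pb_P$ associated with
$|f|^q$ at height $(\lambda/\ell)^q$. Then $|g|\lesssim\lambda/\ell$ and
$\|g\|_q\lesssim\|f\|_q$. The functions $b_P$ have mean zero and are supported
in disjoint dyadic squares $P$, with
\[
\|b_P\|_q^q\lesssim(\lambda/\ell)^q|P|,\qquad
\sum_P|P|\le(\ell/\lambda)^q\|f\|_q^q.
\]
By \eqref{E:decomp},
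$|\{\mathcal T_\ell g>\lambda\}|\lesssim\ell^{q-r}\lambda^{-q}\|f\|_q^q$, and
$\ell^{q-r}\le B^q$.

For the block $\Z\cap[lN,(l+1)N)$, call $P$ \emph{near} if its side $2^i$
satisfies $(l-10)N\le i<(l+2)N$. Each square is near for boundedly many blocks.
We apply \eqref{E:block} in each block to the sum of the near $b_P$. The sum
over all blocks is $O(B^q\lambda^{-q}\|f\|_q^q)$.

If $P$ is not near for the block of $k$, then $k>i+10N$ or $k<i-N$. We have
$\|\nabla(\mu*\Psi)\|_1\lesssim2^{8N}$ and
$\int|y|\,|\mu*\Psi(y)|\,dy\lesssim1$. In the two cases these bounds give,
respectively,
\[
\|T_kb_P\|_1\lesssim2^{i-k+8N}\|b_P\|_1,\qquad
\|T_kb_P\|_{L^1(\R^2\setminus3P)}\lesssim2^{k-i}\|b_P\|_1.
\]
Off $\bigcup3P$, the sum of all these terms therefore has $L^1$ norm
$O(2^{-N}\ell^{-1}\lambda\sum|P|)$. So it exceeds $\lambda$ only on a set of
measure $O(\sum|P|)$, and the proposition follows.
\end{proof}

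Now assume $(F_r)$ with $q_0<r<2$. For $q=r$, the inequalities in
\eqref{E:cond} read $r<3-2/r$ and $r<3(r-1)/(2-r)$. The first holds because
$1<r<2$, and the second because $r>q_0$. We may therefore fix $q<r$ for which
\eqref{E:cond} still holds. For $f=\chi_E$, Proposition \ref{P:below} and
\eqref{E:decomp} give
\[
\Big\|\sum_{\ell>\lambda}\mathcal T_\ell f\Big\|_{L^{q,\infty}}
\lesssim\lambda^{1-r/q}|E|^{1/q},\qquad
\Big\|\sum_{\ell\le\lambda}\mathcal T_\ell f\Big\|_2
\lesssim\lambda^{1-r/2}|E|^{1/2}.
\]
Each sum thus exceeds $\lambda$ on a set of measure $O(\lambda^{-r}|E|)$. This
proves restricted weak type $(r,r)$.

\subsection{Necessity of $(F_q)$}\label{SS:nec}
We use the strip example of \cite{SW}, which works for every $1<q<\infty$. Fix
$\theta$ and a small $\delta$. Let $d\sim1$ be the distance from the origin to
the supporting line with outer normal $\theta$. With a large constant $C$, put
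\begin{align*}
E&=\{x:|\langle x,\theta^\perp\rangle|\le C,\ |\langle x,\theta\rangle|\le2\delta\},\\
R_k&=\{x:|\langle x,\theta^\perp\rangle|\le1,\ |\langle x,\theta\rangle-2^kd|\le\delta\}.
\end{align*}
For $\sqrt\delta\le2^k\le1$, the rectangles $R_k$ are disjoint and
$\MM\chi_E\ge\Lambda(\theta,\delta)$ on each of them. Restricted weak type
$(q,q)$ therefore forces
$\Lambda(\theta,\delta)^q\,\delta\log(1/\delta)\lesssim\delta$, which is
$(F_q)$. The proof of Theorem \ref{T:char} is complete.

\section{Proof of Theorem \ref{T:sharp}}\label{S:sharp}

\subsection{Proof of \eqref{E:bound}}
Let $q>2$, and choose $\tilde r$ with $\max\{r,2\}<\tilde r<\min\{q,3\}$. Then
$(F_{\tilde r})$ holds, so $\MM$ is of restricted weak type
$(\tilde r,\tilde r)$. Interpolation with $L^\infty$ gives \eqref{E:bound}.

Let $q\le2$, and choose $1<\tilde q<q$ with $r<r_*(\tilde q)$. Let $p$ be the
exponent conjugate to $\tilde q$. Then
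\[
r<\tilde q<1+\frac2p,\qquad r<\frac{3(\tilde q-1)}{2-\tilde q}=\frac3{p-2}.
\]
By Proposition \ref{P:below}, the weak type $(\tilde q,\tilde q)$ norms of the
$\mathcal T_\ell$ are bounded by a positive power of $\ell$. We sum them in
\eqref{E:decomp} and interpolate with $L^\infty$.

\subsection{Optimality of the condition $r<r_*(q)$}
Fix $r>0$. We cut many almost flat sides into the parabola
$\gamma_0(t)=t^2/2-1$. Here $\T=\R/\Z$, and $\|\cdot\|$ denotes the distance to
$\Z$.

\emph{The domain.}
For every large integer $m$, let
\[
\delta=2^{-m^2},\quad S=\frac{2^{-m-2}}\delta,\quad N=\delta^{-r},\quad
K=\lceil(2r+10)m^2\rceil,\quad n=\Big\lfloor\frac N{2K}\Big\rfloor.
\]
Thus $S=\delta^{-1+o(1)}$ and $n=\delta^{-r+o(1)}$ as $m\to\infty$. Put
$s=\frac582^{-m}$ and $t_b=s+b\delta$ for $1\le b\le S$. Numbers
$\tau_{i,b}\in\T$, $1\le i\le n$, will be specified below. We choose real
numbers $c_b$ with
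\[
\Big|c_b+1+\frac{t_b^2}2-0.045\,\delta^2\Big|\le2^{1-K},\qquad
\|2^{iK}c_b-\tau_{i,b}\|\le2^{1-K}\quad(1\le i\le n).
\]
To obtain them, start from $-1-t_b^2/2+0.045\,\delta^2$. At the $i$th stage, add
a number of modulus at most $2^{-iK}$ so that $2^{iK}c_b=\tau_{i,b}$ in $\T$.
The later corrections change $2^{iK}c_b$ by at most $2^{1-K}$.

The convex function
\[
\gamma_{m,b}(t):=t_bt+c_b+2^{-N}(t-t_b)^2
\]
exceeds $\gamma_0$ precisely on an interval centered at $t_b$, of radius between
$\delta/4$ and $\delta/3$. Call this interval a \emph{side}, and call
$\{|t-t_b|<\delta/2\}$ its \emph{window}. All the windows are disjoint. Let
$\gamma$ be the supremum of $\gamma_0$ and all the $\gamma_{m,b}$, let
$\Gamma(t)=(t,\gamma(t))$, and let
\[
\Omega:=\{x:\gamma(x_1)<x_2<-\gamma_0(x_1)\}.
\]

We check $(F_r)$. Let $I$ be an interval of length $h\le1$. If $I$ meets a side
with $\delta\ge h/100$, then it covers at least a length $h/600$ of the
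corresponding window. There $\gamma''\ge2^{-N}\ge2^{-Ch^{-r}}$. Otherwise the
sides occupy less than three quarters of $I$, and $\gamma''=1$ on the rest. In
both cases $\gamma'$ increases by at least $2^{-Ch^{-r}}$ across $I$.

It follows that the endpoints and the middle point of an arc of horizontal
length $h$ span a triangle of area at least $2^{-Ch^{-r}}$. The same holds on
the upper half of $\partial\Omega$. If the arc lies in a cap of height
$\delta'$, this area is $O(\delta')$, and $(F_r)$ follows.

On the other hand, each side lies in a cap of height $2^{-N}$ and has length at
least $\frac12N^{-1/r}$. Thus $(F_q)$ fails for $q<r$. By
Subsection \ref{SS:nec}, so does restricted weak type $(q,q)$. It remains to
treat the cases $r>3$ and $3(q-1)/(2-q)<r\le3$, $q<2$.

\emph{Periodic test functions.}
Fix $m$ and define $\pi:\R^2\to\T^2$ by $\pi(x)=(\delta x_1,x_2-sx_1)$. Let
$k=iK$ and $|t-t_b|\le\delta/4$, and write $v=\pi(x)$ and
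$v'=\pi(x-2^k\Gamma(t))$. Since $v_2-bv_1=x_2-t_bx_1$ in $\T$, we have
\begin{equation}\label{E:align}
v_1'=v_1-2^k\delta t,\qquad
\|(v_2'-bv_1')-(v_2-bv_1-\tau_{i,b})\|\le2^{1-K}+2^{-N/2}\le\delta^{r+2}.
\end{equation}
Suppose that $\MM$ is of restricted weak type $(q,q)$. Let $E,G\subset\T^2$ be
such that, at each point of $\pi^{-1}(G)$, the integral defining
$\MM\chi_{\pi^{-1}(E)}$ is at least $\lambda$ for some $k\in\{K,2K,\dots,nK\}$.
Truncating $\pi^{-1}(E)$ to discs of radius tending to infinity, we obtain
\begin{equation}\label{E:transfer}
\lambda^q|G|\lesssim|E|,
\end{equation}
with a constant independent of $m$.

\emph{The case $r>3$.}
Let $1/\epsilon=\lfloor(n/S)^{1/2}\rfloor$. The grid
$(\epsilon/S)\Z\times\epsilon\Z$ has $S/\epsilon^2\le n$ points in $\T^2$. List
them as $z^1,\dots,z^n$, with repetitions if necessary, and choose
$\tau_{i,b}=z_2^i-bz_1^i$. Let
\[
E=\bigcup_{b=1}^S\{v:\|v_2-bv_1\|\le3\epsilon\}.
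\]
For every $v\in\T^2$ there is $i$ with $\|v_1-z_1^i\|\le\epsilon/S$ and
$\|v_2-z_2^i\|\le\epsilon$. For this $i$, \eqref{E:align} shows that $v'\in E$
for all $b$ and all $|t-t_b|\le\delta/4$. Hence \eqref{E:transfer} applies with
$G=\T^2$ and $\lambda=S\delta/2=\delta^{o(1)}$. But
\[
|E|\le6S\epsilon=\delta^{(r-3)/2+o(1)},
\]
so \eqref{E:transfer} fails for large $m$, for every finite $q$.

\emph{The case $r\le3$.}
Let $\epsilon=1/(nS)\ge\delta^{r+1}$, and put
\[
G=\bigcup_{i,b}\{v:\|v_2-bv_1-\tau_{i,b}\|\le\epsilon/2\},\qquad
E=\{v:\|v_1\|\le\epsilon/S,\ \|v_2\|\le2\epsilon\}.
\]
If the $\tau_{i,b}$ are independent and uniformly distributed, a given point
lies outside $G$ with probability $(1-\epsilon)^{nS}\le e^{-1}$. We can
therefore fix them so that $|G|\ge1/2$.

Let $v\in G$, and take the corresponding $i$ and $b$. By \eqref{E:align},
$\|v_2'-bv_1'\|\le\epsilon$ for $|t-t_b|\le\delta/4$. As $t$ runs through this
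interval, $v_1'$ winds around $\T$ at least once. Hence $\|v_1'\|\le\epsilon/S$
for a proportion at least $\epsilon/S$ of these $t$, and then $v'\in E$. So
\eqref{E:transfer} applies with $\lambda=\delta\epsilon/(2S)$. Since
$|E|=8\epsilon^2/S$, it gives
\[
1\gtrsim\Big(\frac{\delta\epsilon}S\Big)^q\frac S{\epsilon^2}
=\delta^{3(q-1)-r(2-q)+o(1)}.
\]
If $q<2$ and $r>3(q-1)/(2-q)$, this fails for large $m$. The proof of
Theorem \ref{T:sharp} is complete.

\end{document}
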